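\documentclass{amsart}

\usepackage[left=25mm,right=25mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amssymb}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\J}{\overline{J}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ord}{ord}
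\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The coherent cohomological dimension of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-coherent sheaf on the moduli space $\modm_g$ of smooth genus $g$ curves has vanishing cohomology in degrees above $g-2$. This is the cohomological form of a conjecture of Looijenga. It holds in every characteristic and is sharp over the complex numbers. We obtain corresponding bounds for pointed curves and for all open unions of strata in $\M_{g,n}$. As an application, we prove a vanishing theorem for constructible sheaves which contains both Diaz's bound for complete subvarieties and Harer's bound for complex local systems.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

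The decomposition of moduli space into cells indexed by fatgraphs is transcendental, but its lattice points are algebraic curves equipped with morphisms to $\bp^1$. Do and Norbury \cite{DNoCou} counted these points in $\M_{g,n}$ and found in the answer two invariants that fatgraphs are known to compute, namely the orbifold Euler characteristic and the intersection numbers of psi-classes. A third consequence of the decomposition has lacked an explanation within algebraic geometry. This is Harer's theorem \cite{HarVir} that $\modm_g$, of real dimension $6g-6$, has virtual cohomological dimension only $4g-5$. The excess $g-2$ over the complex dimension also appears in Diaz's bound for the dimension of a complete subvariety of $\modm_g$ \cite{DiaBou} and in Looijenga's theorem that the tautological ring vanishes above degree $g-2$ \cite{LooTau}.

Looijenga conjectured that $\modm_g$ can be covered by $g-1$ affine open sets, which would account for these coincidences \cite{FLoRem,HLoMap}. The conjecture predicts the value of the following invariant.

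\begin{definition}
The {\em coherent cohomological dimension} $\cd(X)$ of a variety $X$ is the least integer $c\geq 0$ such that $H^q(X,\cf)=0$ for all $q>c$ and all quasi-coherent sheaves $\cf$ on $X$. For a moduli stack of curves, we use the coarse space.
\end{definition}

Fullarton and Putman \cite{FPuHig} proved that $\cd(\modm_g)\geq g-2$ over $\bc$, and Brendle, Broaddus and Putman \cite{BBPHig} proved that $\cd(\modm_{g,n})\geq g-1$ for $n\geq1$. To our knowledge, the matching upper bounds were available only for $g\leq5$, where Fontanari and Pascolutti \cite{FPaAff} constructed the conjectured covers. For general $g$, the closest result is Mondello's bound of $2g-2$ for the Dolbeault cohomological dimension \cite{MonCoh}. The strata of the Weierstrass flag, which were the natural candidates for affine pieces, are almost never affine \cite{AMoTwo}.

In this paper, we establish the predicted bound in all genera.

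\begin{theorem} \label{th:main}
Let $g\geq2$ and $n\geq1$. Over any algebraically closed field,
\[
\cd(\modm_g)\leq g-2 \qquad\text{and}\qquad \cd(\modm_{g,n})\leq g-1 .
\]
Over $\bc$, both inequalities are equalities.
\end{theorem}

The assertion of equality just combines the upper bounds with \cite{BBPHig,FPuHig}. Using the stratification of $\M_{g,n}$ by dual graphs, we can extend the upper bounds to partial compactifications. Call an irreducible component of a stable curve {\em rational} if its normalisation has genus zero.

\begin{theorem} \label{th:strata}
Let $g\geq2$ and $n\geq0$, and let $X\subset\M_{g,n}$ be an open union of strata. If every curve in $X$ has at most $k$ rational components, then
\[
\cd(X)\leq g-1+k .
\]
In particular, the space of curves of compact type has coherent cohomological dimension at most $2g-3+n$. For $n\geq1$, the space of curves with rational tails has coherent cohomological dimension at most $g-2+n$.
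\end{theorem}

This is the cohomological form of the extension of Looijenga's conjecture due to Roth and Vakil \cite{RVaAff}. The same number $g-1+k$ governs the vanishing theorem of Graber and Vakil for tautological classes \cite{GVaRel}.

Over the complex numbers, Theorem~\ref{th:main} has the following topological consequence.

\begin{theorem} \label{th:constr}
Let $g\geq2$, let $Z$ be a complex variety with a finite morphism to $\modm_g$, and let $\cf$ be an algebraically constructible sheaf of complex vector spaces on $Z$. Then
\[
H^q(Z,\cf)=0 \qquad\text{for } q>\dim Z+g-2 .
\]
The same holds for $\modm_{g,n}$ with $n\geq1$, if $g-2$ is replaced by $g-1$.
\end{theorem}

When $Z$ is a level cover and $\cf$ is a local system, this is Harer's bound $4g-5$, now obtained without fatgraphs. When $Z$ is complete and $\cf$ is constant, it is Diaz's bound $\dim Z\leq g-2$. Bounds of this form were announced in a preprint of Looijenga \cite{LooAmp}, which to our knowledge has not been published.

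\begin{remark} \label{th:idea}
Our starting point is a known mechanism. Psi-classes are positive, yet they can be pulled back from the theta class of the Jacobian, which has only $g$ directions of positivity. Arguments of this kind give relations in the tautological ring \cite{RWiRel}, and the proof of Diaz's theorem by Grushevsky and Krichever \cite{GKrUni} is a transcendental relative.

To apply the mechanism to sheaves one needs ampleness on a compactification. Here one meets the {\em ghost components} of \cite{DNoCou}, which carry no labeled point: $\psi$ is trivial on any family in which only ghosts vary. Ampleness can be restored by subtracting a boundary divisor, but a cohomology class need not lift to the twisted sheaf.

We overcome this with many auxiliary points. They are placed so that each node of each singular curve is hit by one of them, which forces theta functions to vanish to high order along the entire boundary. That vanishing pays for the twist. We then let the auxiliary points move freely. Doing so raises the degree of our cohomology class by the number of points, and we show that the vanishing range moves by no more than this.
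\end{remark}

\begin{remark}
We do not construct an affine cover or an affine stratification, so those stronger forms of Looijenga's conjecture are not settled here. All coherent cohomology in this paper is algebraic.
\end{remark}

Section~\ref{sec:light} proves a vanishing result on spaces of curves with auxiliary points. Section~\ref{sec:base} selects the compactification on which we work, and Section~\ref{sec:theta} builds a complex from theta functions. These are combined in Section~\ref{sec:vanishing} to prove Theorem~\ref{th:main}. Theorems~\ref{th:strata} and \ref{th:constr} are deduced in Section~\ref{sec:strat}.

\section{Curves with light points} \label{sec:light}

We fix $g\geq2$ and an algebraically closed field. Varieties are integral. We often write line bundles additively, so that $\cf(L)$ is the twist of $\cf$ by $L$. Let $\psi$ denote the cotangent line class on $\M_{g,1}$. We need the following theorem of Keel \cite[Theorem~0.4]{KeeBas}.
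\begin{enumerate}
\item[(K)] The class $\psi$ is nef, and $\psi^{\dim Z}\cdot Z>0$ for every subvariety $Z\subset\M_{g,1}$ that meets $\modm_{g,1}$.
\end{enumerate}

Let $B$ be a normal projective variety with a morphism to the stack $\M_{g,1}$, and suppose that the preimage $U\subset B$ of $\modm_{g,1}$ is non-empty. Write $\cc\to B$ for the family of stable pointed curves.

For a finite set $I$ of non-negative integers containing $0$, consider Hassett's stack of genus $g$ curves with points $(w_i)_{i\in I}$ of very small weight \cite{HasMod}. The points lie in the smooth locus and may coincide. Each smooth rational component has at least three nodes, or else has two nodes and carries a point. Forgetting all points except $w_0$ maps this stack to $\M_{g,1}$, and we define $Y_I$ to be its fibre product with $B$. Let $\omega_i$ be the cotangent line class at $w_i$, and let $\Delta_{ij}=\Delta_{ji}$ be the locus where $w_i=w_j$. We use the following standard properties.
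\begin{enumerate}
\item[(H1)] For $0\neq j\in I$, the forgetful map $Y_I\to Y_{I\setminus j}$ is the universal curve. Thus $Y_{\{0\}}=B$ and $Y_{\{0,j\}}=\cc$. Each $Y_I$ is a normal projective variety, flat and Gorenstein over $B$, and over $U$ it is a fibre power of $\cc$.
\item[(H2)] For $i<j$, the locus $\Delta_{ij}$ is a Cartier divisor. It is the image of a section of the map in (H1), and so is identified with $Y_{I\setminus j}$. The classes $\Delta_{ij}$, $\omega_j$ and $\Delta_{jl}$ restrict on it to $-\omega_i$, $\omega_i$ and $\Delta_{il}$. Classes not involving $j$ keep their names.
\item[(H3)] The classes $\omega_i$ and $\Delta_{ij}$ are compatible with pullback by forgetful maps. The class $\omega_i$ is the pullback of $\psi$ by the map that remembers only $w_i$, so it is nef. The class $\omega_j+\sum_{i\neq j}\Delta_{ij}$ is relatively ample for the map in (H1).
\end{enumerate}
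It follows that $\Delta_{ij}+\omega_i$ and $\Delta_{ij}+\omega_j$ are nef. Indeed, they are trivial on $\Delta_{ij}$, and both summands are non-negative on any curve not contained in $\Delta_{ij}$.

Fix $n\geq1$, put $Y=Y_{\{0,\ldots,n\}}$, and let $\pi:Y\to B$ be the projection. A {\em tautological class} is an integer combination of the $\omega_i$ and $\Delta_{ij}$. A {\em diagonal} is a subvariety of $Y$ obtained by applying (H2) zero or more times. There are finitely many diagonals, and each is identified with some $Y_I$.

\begin{definition}
A vector bundle $\cv$ on $Y$ is {\em nef-acyclic} if $H^q(Z,\cv|_Z(L))=0$ for every $q>0$, every diagonal $Z$, and every nef line bundle $L$ on $Z$.
\end{definition}

By Fujita's vanishing theorem \cite{FujVan}, any vector bundle becomes nef-acyclic after twisting by a large multiple of an ample class.

\begin{lemma} \label{th:merge}
Let $\cv$ be nef-acyclic and let $Z=Y_I$ be a diagonal, where $I=\{0\}\sqcup I'$ and $I'\neq\emptyset$. Consider the class
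\[
L=a_0\omega_0+\sum_{i\in I'}(a_i\omega_i+c_i\Delta_{0i})-\sum_{i,j\in I',\ i<j}d_{ij}\Delta_{ij}
\]
on $Z$. Suppose that all $a_i$, $c_i$ and $d_{ij}$ are non-negative integers and that
\begin{equation} \label{eq:cover}
\sum_{i\in I'}\max(c_i-a_i,0)\leq a_0 .
\end{equation}
Then $H^q(Z,\cv|_Z(L))=0$ for $q\geq|I'|$.
\end{lemma}

\begin{proof}
We use induction on $|I'|$ and then on $\sum d_{ij}$. Suppose first that all $d_{ij}$ vanish. For each $i$, pair $\min(a_i,c_i)$ copies of $\Delta_{0i}$ with $\omega_i$ and pair the remaining copies with $\omega_0$. This is possible by (\ref{eq:cover}), and it expresses $L$ as a sum of nef classes. So the cohomology vanishes for $q\geq1$.

Now suppose that some $d_{ij}$ is positive, so that $|I'|\geq2$, and put $L'=L+\Delta_{ij}$. There is an exact sequence
\[
H^{q-1}\big(\Delta_{ij},\cv(L')|_{\Delta_{ij}}\big)\to H^q(Z,\cv|_Z(L))\to H^q(Z,\cv|_Z(L')).
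\]
The right hand group vanishes for $q\geq|I'|$ by induction. By (H2), the restriction of $L'$ to $\Delta_{ij}=Y_{I\setminus j}$ has the form required in the lemma, with $a_i$, $c_i$ and $d_{il}$ replaced by
\[
a_i+a_j+d_{ij}-1,\qquad c_i+c_j\qquad\text{and}\qquad d_{il}+d_{jl}.
\]
This replacement does not increase the left side of (\ref{eq:cover}). By induction, the left hand group vanishes for $q-1\geq|I'|-1$.
\end{proof}

Put $b_j=10^{n-j}$ for $1\leq j\leq n$, and consider the degree zero divisor
\[
\nu=\sum_{j=1}^nb_j(w_j-w_0)
\]
on the universal curve over $Y$. Let $\langle\ ,\ \rangle$ denote the Deligne pairing \cite{DelDet} and define $P=\langle\nu,\nu\rangle^{-1}$. We have $\langle w_i,w_i\rangle=-\omega_i$ and $\langle w_i,w_j\rangle=\Delta_{ij}$. For $1\leq j\leq n$, let
\[
Z_j=\Delta_{01}\cap\cdots\cap\Delta_{0,j-1}=Y_{\{0,j,\ldots,n\}},
\]
so that $Z_1=Y$. With $\beta_j=b_j+\cdots+b_n$, bilinearity gives
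\begin{equation} \label{eq:P}
P|_{Z_j}=\beta_j^2\,\omega_0+\sum_{i\geq j}\big(b_i^2\,\omega_i+2\beta_jb_i\,\Delta_{0i}\big)-\sum_{j\leq i<l}2b_ib_l\,\Delta_{il}.
\end{equation}
For a positive integer $N_0$, define the ideal sheaf
\[
\ci_{N_0}=\sum_{j=1}^n\co_Y(-N_0b_j^2\,\Delta_{0j}).
\]
It is trivial away from the {\em small diagonal}, where $w_0=w_1=\cdots=w_n$.

\begin{proposition} \label{th:amplitude}
Let $\Lambda$ be a tautological class. If $N_0$ is sufficiently large, then for every nef-acyclic $\cv$ and every integer $N$ with $N_0\leq N\leq2N_0$,
\[
H^q\big(Y,\cv\otimes\ci_{N_0}(NP-\Lambda)\big)=0\qquad\text{for } q\geq n .
\]
\end{proposition}

\begin{proof}
By (H2), local equations for $\Delta_{01},\ldots,\Delta_{0n}$ form a regular sequence. Let $\ci^{(j)}$ be the sum of the first $j$ ideals in the definition of $\ci_{N_0}$, with $\ci^{(0)}=0$. Then
\[
\ci^{(j)}/\ci^{(j-1)}\cong(\co_Y/\ci^{(j-1)})(-N_0b_j^2\,\Delta_{0j}).
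\]
The conormal bundle of $\Delta_{0i}$ is $\omega_0$, so $\co_Y/\ci^{(j-1)}$ has a finite filtration with quotients $\co_{Z_j}(s\omega_0)$, where $s\geq0$. It therefore suffices to check that Lemma~\ref{th:merge} applies on $Z_j$ to the class
\[
L=NP-N_0b_j^2\,\Delta_{0j}+s\omega_0-\Lambda .
\]
The lemma then gives vanishing for $q\geq n-j+1$, and hence for $q\geq n$.

The class $\Lambda$ changes the coefficients by amounts bounded independently of $N_0$, $N$ and $s$. Ignoring it for the moment, (\ref{eq:P}) gives
\[
a_0=N\beta_j^2+s,\qquad a_i=Nb_i^2,\qquad d_{il}=2Nb_ib_l,\qquad c_j=2N\beta_jb_j-N_0b_j^2,\qquad c_i=2N\beta_jb_i\quad(i>j).
\]
Each of these numbers is at least $N$, and $c_i\geq a_i$ for all $i\geq j$. Since $N_0\geq N/2$ and $\beta_j<\frac{10}{9}b_j$, we have
\[
a_0-\sum_{i\geq j}(c_i-a_i)\geq N\sum_{i\geq j}b_i^2+N_0b_j^2-N\beta_j^2\geq\Big(\frac32-\frac{100}{81}\Big)Nb_j^2>\frac N4 .
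\]
Thus the hypotheses of the lemma hold with a margin that grows with $N_0$. For large $N_0$, they survive the subtraction of $\Lambda$.
\end{proof}

\section{Choice of compactification} \label{sec:base}

Let $J\to U$ be the relative Jacobian and let $\mathcal P$ be a universal line bundle on $\cc\times_BJ$. Since $\mathcal P$ has relative degree zero, the line bundle
\[
\Theta=\langle\mathcal P,\mathcal P\rangle^{-1}
\]
on $J$ is canonically independent of the choice of $\mathcal P$. On each fibre it is algebraically equivalent to twice a theta divisor, so it is relatively ample. For a vector space $W$, we write $\bp(W)$ for the space of its one-dimensional quotients.

\begin{proposition} \label{th:base}
One can choose $B$ and $n$ so that $U\to\modm_{g,1}$ is finite and surjective and the following hold.
\begin{enumerate}
\item[(B1)] The map $\pi:Y\to B$ has a section $S$ which avoids the small diagonal. For each geometric point $b$ of $B\setminus U$, the points $w_0,\ldots,w_n$ of the curve $S(b)$ do not all lie on one irreducible component.
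\item[(B2)] There is a closed subscheme $\J\subset\bp(W)\times B$, flat over $B$, whose restriction over $U$ is $J$. Moreover, $\co(1)|_J\cong\Theta^r\otimes A$ for some $r\geq1$ and some line bundle $A$ on $B$.
\item[(B3)] There is an effective Cartier divisor $D$ with support $B\setminus U$ such that $a\psi-D$ is ample for some integer $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Begin with a normal projective variety $B$ that is finite and surjective over the stack $\M_{g,1}$; see \cite{KolPro}. We replace $B$ first by a finite cover and then by normal projective birational models that do not change $U$. Conditions (B1) and (B2) are preserved by such base changes.

\smallskip
\noindent{\em Condition (B1).} Let $\Sigma\subset\cc$ be the closed set of nodes of fibres. Choose a very ample line bundle $H$ on $\cc$ such that $I_\Sigma\otimes H$ is globally generated, and fix $l>\dim B$. Consider the space $Q=H^0(\cc,I_\Sigma\otimes H^{l+1})$. Its restriction to any component of any fibre has dimension at least $l+1$. To see this, multiply a section of $I_\Sigma\otimes H$ that is non-zero on the component by forms of degree $l$.

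Call an element of $Q$ {\em bad at $b$} if it vanishes on a component of $\cc_b$, or if $\cc_b$ is smooth and the element has no zero on $\cc_b$ other than $w_0$. The elements that are bad at $b$ lie in finitely many linear subspaces of codimension at least $l$. Since $l>\dim B$, a general element is bad nowhere. Its zero divisor $T$ is finite and flat over $B$, contains $\Sigma$, and meets each smooth fibre in some point other than $w_0$.

Replace $B$ by its normalisation in a finite normal field extension containing the function fields of all components of $T$. By flatness, every component of the pullback of $T$ dominates $B$. Each such component is finite and birational over the normal variety $B$, and so is a section. Call these sections $s_1,\ldots,s_n$. Every node of a fibre is $s_j(b)$ for some $j$, and in a smooth fibre some $s_j(b)$ differs from $w_0$.

The sections $s_j$ define a section of $\pi$ over $U$. After replacing $B$ by the normalised closure of its image, we obtain a section $S$ over all of $B$, whose projection to $Y_{\{0,j\}}=\cc$ is $s_j$. If $w_j$ and $w_0$ lie on the same component of $S(b)$, then this component survives when the other points are forgotten, so $s_j(b)$ is a smooth point of $\cc_b$. For $b\notin U$, this cannot happen for every $j$. Thus (B1) holds.

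\smallskip
\noindent{\em Condition (B2).} For suitable $r$ and $A$, a finite-dimensional space $W$ of sections of $\Theta^r\otimes A$ embeds $J$ as a closed subscheme of $\bp(W)\times U$. This gives a morphism from $U$ to the Hilbert scheme of $\bp(W)$. Replace $B$ by the normalised closure of its graph, and let $\J$ be the pullback of the universal family.

\smallskip
\noindent{\em Condition (B3).} The augmented base locus of a nef line bundle is the union of the subvarieties on which it is not big. This is Nakamaye's theorem, which holds over any field by \cite{BirAug}. By (K) and the finiteness of $U\to\modm_{g,1}$, the augmented base locus of $\psi$ on $B$ is disjoint from $U$. So there are an ample class $H'$ and an integer $a'$ such that $a'\psi-H'$ has no base points in $U$.

Replace $B$ by the normalised blow-up of the base ideal, and let $E$ be the Cartier divisor defined by this ideal. Then $a'\psi-H'-E$ is globally generated and $cH'-E$ is ample for large $c$. Hence $ca'\psi-(c+1)E$ is ample. A large multiple of this class remains ample after subtracting the pullback of the boundary divisor of $\M_{g,1}$, and this gives (B3).
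\end{proof}

From now on, we fix $B$, $n$ and the data in (B1)--(B3). We write $Y_U=\pi^{-1}(U)$.

\section{Theta functions} \label{sec:theta}

For each $m\geq1$, the divisor $m\nu$ defines a morphism $f_m:Y_U\to J$ over $U$, and $f_m^*\Theta\cong P^{m^2}$. We need to know how sections pulled back by $f_m$ behave at the boundary. The next lemma is a case of N\'eron's theory of local heights \cite{NerQua}, and we include the short proof.

\begin{lemma} \label{th:neron}
Let $O$ be a discrete valuation ring, and let $X\to\Spec O$ be a nodal curve with smooth generic fibre. Let $\nu$ be an integer combination of sections through the smooth locus, of total degree zero, and let $s$ be a section of $\Theta^r$ on the Jacobian of the generic fibre. Regard its value $s(m\nu)$ as a rational section of $\langle\nu,\nu\rangle^{-rm^2}$. Then there are constants $e\geq0$ and $C$ such that
\[
\ord s(m\nu)\geq erm^2-C
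\]
for all sufficiently divisible $m$. If $\nu$ has non-zero degree on some component of the geometric special fibre, then we may take $e>0$.
\end{lemma}

\begin{proof}
We may assume that $O$ is strictly henselian, with uniformiser $t$. We may also replace $X$ by its minimal resolution, which is again nodal. This changes neither $\langle\nu,\nu\rangle$ nor the non-zero degrees of $\nu$ on components.

The intersection form on the components of the special fibre is negative semi-definite, with kernel spanned by the whole fibre. So there is a vertical $\bq$-divisor $\Phi$ such that $\nu+\Phi$ has degree zero on each component. Put $e=-\Phi^2=\nu\cdot\Phi$. Then $e\geq0$, with equality only if $\nu$ already has degree zero on each component.

Line bundles with degree zero on each component are parametrised by the smooth scheme $\Pic^0_{X/O}$, which is of finite type over $O$ \cite[Chapter~9]{BLRNer}. The formula $\langle\mathcal P,\mathcal P\rangle^{-1}$ extends $\Theta$ to this scheme, and $t^Cs$ is a regular section for some $C$. If $m\Phi$ is integral, then $L=\co_X(m\nu+m\Phi)$ is an $O$-point of $\Pic^0_{X/O}$. Therefore
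\[
t^Cs(m\nu)\in\langle L,L\rangle^{-r}.
\]
The Deligne pairing of a line bundle with a vertical divisor is the closed point multiplied by their intersection number, compatibly with the trivialisation on the generic fibre. Since $2\nu\cdot\Phi+\Phi^2=e$, we obtain $\langle L,L\rangle^{-1}=t^{em^2}\langle\nu,\nu\rangle^{-m^2}$ as lattices in their common generic fibre. The lemma follows.
\end{proof}

We now express the structure sheaf in terms of high powers of $P$, at the cost of a shift in degree of at most $g$. The construction is Beilinson's resolution \cite{BeiCoh}. Resolutions of the diagonal were used in a similar way by Totaro \cite{TotLin} to study partial vanishing. Put $M=\dim W-1$.

\begin{proposition} \label{th:complex}
There are bounded complexes $V_0,\ldots,V_M$ of vector bundles on $B$, concentrated in degrees at most $g$, with the following property. For every $k\geq0$, there are arbitrarily large integers $m$ for which one can find a perfect complex $\ce$ on $Y$ satisfying the following conditions.
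\begin{enumerate}
\item[(E1)] The complex $\ce$ is an iterated extension of the complexes $\pi^*V_i\otimes P^{(2M-i)rm^2}[i]$ for $0\leq i\leq M$.
\item[(E2)] There are morphisms
\[
\alpha:\co_B\to(S^*\ce)(-kD)\qquad\text{and}\qquad\beta:\ce|_{Y_U}\to\co_{Y_U}
\]
in the derived categories such that $S^*\beta\circ\alpha|_U$ is the identity of $\co_U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{th:neron} to a basis of $W$ at the generic point of each of the finitely many components of $Y\setminus Y_U$. Since $Y$ is normal and $e\geq0$, there is an integer $c$ such that, for all sufficiently divisible $m$, pullback by $f_m$ gives a linear map
\[
\phi:W\to H^0(Y,\cl),\qquad\text{where}\quad\cl=P^{rm^2}\otimes\pi^*A(cD).
\]
It is important that $c$ does not depend on $m$.

Next apply the lemma to the family of curves given by $S$, at the generic point of each component of $D$. By (B1), the special fibre has a component that contains some $w_j$ but not $w_0$. The degree of $\nu$ on this component is positive, so $e>0$. Since $B$ is normal, it follows that for all sufficiently large and divisible $m$, the restriction $\phi_S:W\to H^0(B,S^*\cl)$ factors through a map
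\[
\phi':W\to H^0\big(B,(S^*\cl)(-kD)\big).
\]
Fix such an $m$.

Let $\mathcal R$ be the kernel of $W\otimes\co\to\co(1)$ on $\J$. It is a vector bundle of rank $M$. Put $t=2M$, and let $K$ be the Koszul complex on $\J$ whose term in degree $-i$ is
\[
\textstyle\bigwedge^i\mathcal R(-t)\otimes\Sym^{t-i}W\qquad(0\leq i\leq M).
\]
It resolves $\Sym^t(\co(1))\otimes\co(-t)=\co_{\J}$.

Suppose that $X$ is a scheme over $B$, that $\mathcal N$ is a line bundle on $X$, and that $\chi:W\to H^0(X,\mathcal N)$ is a linear map. On $\J\times_BX$, contraction with the composite $\mathcal R\to W\otimes\co\to\mathcal N$ defines a Koszul complex $K(\chi)$, whose term in degree $-i$ is
\[
\textstyle\bigwedge^i\mathcal R(-t)\boxtimes\mathcal N^{t-i}.
\]
The maps $\Sym^{t-i}W\to H^0(X,\mathcal N^{t-i})$ give a chain map from the pullback of $K$ to $K(\chi)$. Let $\ce(\chi)$ be the derived direct image of $K(\chi)$ on $X$. Since $K$ resolves the structure sheaf, we obtain a morphism
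\[
\alpha(\chi):\co_X\to\ce(\chi).
\]
The projection $p:\J\to B$ is flat and projective. Hence $\ce(\chi)$ is perfect, and both $\ce(\chi)$ and $\alpha(\chi)$ commute with base change in $X$.

Define $\ce=\ce(\phi)$. Filtering $K(\phi)$ by its terms gives (E1), with
\[
V_i=Rp_*\big(\textstyle\bigwedge^i\mathcal R(-t)\big)\otimes A(cD)^{t-i}.
\]
These perfect complexes do not depend on $k$ or $m$. The fibres of $p$ have dimension $g$ and $B$ is projective, so each $V_i$ is represented by a bounded complex of vector bundles in degrees at most $g$.

To define $\beta$, restrict $K(\phi)$ to the graph of $f_m$ over $Y_U$. There $\cl$ is identified with $\co(1)$, and the map $\mathcal R\to\cl$ is zero. So the restricted complex has zero differential, and it projects onto its degree zero term $\co(-t)\otimes\cl^t=\co$. Restriction followed by this projection gives $\beta$. On the graph, the composite $K\to K(\phi)\to\co$ is the augmentation of $K$. Therefore $\beta\circ\alpha(\phi)|_{Y_U}$ is the identity.

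Finally, $t-i\geq1$ for all $i\leq M$, so there are inclusions
\[
\big((S^*\cl)(-kD)\big)^{t-i}\subset(S^*\cl)^{t-i}(-kD).
\]
They define a chain map $K(\phi')\to K(\phi_S)(-kD)$, which is the identity over $U$. Let $\alpha$ be the composite
\[
\co_B\xrightarrow{\ \alpha(\phi')\ }\ce(\phi')\longrightarrow\ce(\phi_S)(-kD)=(S^*\ce)(-kD).
\]
Over $U$, it agrees with $S^*\alpha(\phi)$. This proves (E2).
\end{proof}

\section{Vanishing of coherent cohomology} \label{sec:vanishing}

The results of the previous sections combine to give the following statement.

\begin{proposition} \label{th:restriction}
For every line bundle $G$ on $B$ and every $q\geq g$, the restriction map $H^q(B,G)\to H^q(U,G)$ is zero.
\end{proposition}

\begin{proof}
Let $\Omega$ be the relative dualising line bundle of $\pi$. By (B3) and (H3), the class
\[
h_0(a\omega_0-\pi^*D)+\sum_{j=1}^nh_j\Big(\omega_j+\sum_{i<j}\Delta_{ij}\Big)
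\]
is ample on $Y$ for suitable integers $h_0\gg h_1\gg\cdots\gg h_n>0$. Only finitely many vector bundles $V$ occur as terms of the complexes $V_0,\ldots,V_M$. By Fujita's theorem, a large multiple $\Lambda-k\pi^*D$ of the ample class above, with $\Lambda$ tautological and $k>0$, makes all of the bundles
\[
\cv=\pi^*(G\otimes V)\otimes\Omega(\Lambda-k\pi^*D)
\]
nef-acyclic. Fix $\Lambda$ and $k$.

Now apply Proposition~\ref{th:complex} with this $k$. Take $m$ so large that Proposition~\ref{th:amplitude} holds for $\Lambda$ with $N_0=Mrm^2$, and put $\ci=\ci_{N_0}$. The exponents $N=(2M-i)rm^2$ in (E1) all lie between $N_0$ and $2N_0$. Hence the sheaves
\[
\pi^*\big(G(-kD)\otimes V\big)\otimes P^N\otimes\ci\otimes\Omega=\cv\otimes\ci(NP-\Lambda)
\]
have no cohomology in degrees $n$ and above. By (E1), the complex $\ce$ is built from the bundles $\pi^*V\otimes P^N$, placed in degrees at most $g$. We conclude that
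\begin{equation} \label{eq:zero}
H^{q+n}\big(Y,\pi^*G(-kD)\otimes\ce\otimes\ci\otimes\Omega\big)=0\qquad\text{for } q\geq g .
\end{equation}

Grothendieck duality for $\pi$ gives
\[
\Hom(S_*\co_B,\Omega[n])=\Hom(R\pi_*S_*\co_B,\co_B)=\Hom(\co_B,\co_B).
\]
Let $\gamma:S_*\co_B\to\Omega[n]$ correspond to the identity, so that $R\pi_*\gamma$ followed by the trace $R\pi_*\Omega[n]\to\co_B$ is the identity. By (B1), the support of $\co_Y/\ci$ is disjoint from $S(B)$. Hence $\gamma$ lifts to a morphism
\[
\widetilde\gamma:S_*\co_B\to\ci\otimes\Omega[n].
\]

Take $x\in H^q(B,G)$ with $q\geq g$. By the projection formula, $\alpha(x)$ is an element of
\[
H^q\big(B,G(-kD)\otimes S^*\ce\big)=H^q\big(Y,\pi^*G(-kD)\otimes\ce\otimes S_*\co_B\big).
\]
Applying $\widetilde\gamma$ gives an element $z$ of the group in (\ref{eq:zero}), so $z=0$.

On the other hand, restrict $z$ to $Y_U$, where the twist by $D$ is trivial, and apply $\beta$ together with the inclusion $\ci\subset\co_Y$. The morphisms $\beta$ and $\gamma$ act on different tensor factors, so (E2) shows that the result is
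\[
\gamma\big(S^*\beta(\alpha(x)|_U)\big)=\gamma(x|_U)\in H^{q+n}(Y_U,\pi^*G\otimes\Omega).
\]
The trace of this class is $x|_U$. Therefore $x|_U=0$.
\end{proof}

We will use the fact that $\cd(X')\leq\cd(X)$ for a finite morphism $X'\to X$, with equality if the morphism is surjective \cite{HarCoh}. In the rest of the paper, $n$ again denotes the number of labeled points.

\begin{proof}[Proof of Theorem~\ref{th:main}]
For a line bundle $G$ on $B$, the group $H^q(U,G)$ is the direct limit of the groups $H^q(B,G(lD))$ as $l\to\infty$. By Proposition~\ref{th:restriction}, it vanishes for $q\geq g$.

Every quasi-coherent sheaf on $U$ is a quotient of a direct sum of restrictions of line bundles on $B$. Descending induction on $q$, starting above $\dim U$, now shows that its cohomology vanishes for $q\geq g$. Thus
\[
\cd(\modm_{g,1})=\cd(U)\leq g-1 .
\]
For $n\geq1$, the forgetful map $\modm_{g,n}\to\modm_{g,1}$ is affine, so $\cd(\modm_{g,n})\leq g-1$.

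Finally, take a variety $T$ that is finite and surjective over the stack $\modm_g$, and let $\rho:C\to T$ be the family of curves. Put $c=\cd(T)=\cd(\modm_g)$, and choose $\cf$ with $H^c(T,\cf)\neq0$. We have $R^1\rho_*(\rho^*\cf\otimes\omega_{C/T})=\cf$, and $H^{c+2}$ vanishes on $T$. So the Leray spectral sequence gives a surjection
\[
H^{c+1}(C,\rho^*\cf\otimes\omega_{C/T})\to H^c(T,\cf).
\]
Since $C$ is finite over $\modm_{g,1}$, we obtain $c+1\leq g-1$. Over $\bc$, the reverse inequalities are proved in \cite{BBPHig,FPuHig}.
\end{proof}

\section{Boundary strata and constructible sheaves} \label{sec:strat}

For a dual graph $G$, write $h(v)$ and $n(v)$ for the genus and valence of a vertex $v$. The stratum $\modm_G\subset\M_{g,n}$ is a finite quotient of $\prod_v\modm_{h(v),n(v)}$.

Coherent cohomological dimension is subadditive for products of quasi-projective varieties. Indeed, every coherent sheaf on a product is a quotient of a sum of external products of line bundles, so one may use the K\"unneth formula and descending induction. The spaces $\modm_{0,n}$ and $\modm_{1,n}$ are affine. Hence Theorem~\ref{th:main} gives
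\begin{equation} \label{eq:stratum}
\cd(\modm_G)\leq\sum_v\max(h(v)-1,0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:strata}]
Pull $X$ back to a projective variety that is finite and surjective over the stack $\M_{g,n}$, and denote the preimage of $\modm_G$ by $X_G$. Add the pieces $X_G$ one at a time, in order of increasing number of edges. At each step, the union $X'$ so far is open, and the new piece $X_G$ is closed in $X'$. Let $\cf$ be quasi-coherent on $X'$. By the exact sequence
\[
H^q_{X_G}(X',\cf)\to H^q(X',\cf)\to H^q(X'\setminus X_G,\cf),
\]
it suffices to show that the left hand group vanishes for $q>g-1+k$.

Suppose that $G$ has $E$ edges and $V$ vertices, of which $V_0$ have genus zero. \'Etale locally on $X'$, the set $X_G$ is cut out by the $E$ smoothing parameters of the nodes. So the local cohomology sheaves $\mathcal H^i_{X_G}(\cf)$ vanish for $i>E$. They are quasi-coherent and supported on $X_G$, so they have no cohomology above degree $\cd(\modm_G)$. By (\ref{eq:stratum}) and the identity $g=\sum h(v)+E-V+1$, the left hand group vanishes above degree
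\[
E+\sum_v\max(h(v)-1,0)=E+\sum_vh(v)-(V-V_0)=g-1+V_0\leq g-1+k .
\]

For the last two assertions, note that a stable curve of compact type has at most $g-2+n$ rational components, while a curve with rational tails has at most $n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:constr}]
Direct image under a finite morphism is exact and preserves constructibility. So we may regard $\cf$ as a sheaf on $\modm_g$ whose support has dimension at most $\dim Z$. Choose a Galois level cover $T\to\modm_g$ with $T$ smooth. The cohomology of $\cf$ is the invariant part of the cohomology of its pullback to $T$, so we may work on $T$.

The perverse cohomology sheaves of $\cf[\dim Z]$ lie in non-positive degrees. It therefore suffices to prove that $H^q(T,\mathcal Q)=0$ for every perverse sheaf $\mathcal Q$ and every $q>g-2$.

By the Riemann--Hilbert correspondence, $\mathcal Q$ is the de Rham complex of a regular holonomic algebraic $\mathcal D$-module $\mathcal N$. The correspondence commutes with direct image to a point \cite[Chapter~7]{HTTDmo}. Hence $H^q(T,\mathcal Q)$ is the Zariski hypercohomology of
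\[
\mathcal N\to\Omega^1_T\otimes\mathcal N\to\cdots\to\Omega_T^{\dim T}\otimes\mathcal N ,
\]
with the last term placed in degree zero. The terms are quasi-coherent and lie in non-positive degrees. So the hypercohomology vanishes above degree $\cd(T)\leq g-2$. The same argument applies to $\modm_{g,n}$, with $g-1$ in place of $g-2$.
\end{proof}

\end{document}
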